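\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\newtheorem*{claim}{Claim}
\newtheorem*{defi*}{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BS}{\mathbb S}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\D}{\partial}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Geometric limits of bounded rank]{A tameness theorem for geometric limits of Kleinian groups of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

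\begin{abstract}
A geometric limit of Kleinian groups with a bounded number of generators need not be finitely generated. We classify those limits that have no rank one cusps. A hyperbolic $3$-manifold without rank one cusps is such a limit if and only if it is obtained from a tame manifold by deleting a discrete sequence of level curves from its ends. It follows that each of these limits is also the geometric limit of an algebraically convergent sequence of faithful representations.
\end{abstract}
\maketitle

\section{Introduction}

In this paper, Kleinian groups are discrete, torsion-free subgroups of $\PSL_2\BC$, and the \emph{rank} of a hyperbolic $3$-manifold $\BH^3/\Gamma$ is the least number of generators of $\Gamma$. A sequence of Kleinian groups converges \emph{geometrically} if it converges in the Chabauty topology. We ask which groups arise as geometric limits of sequences of bounded rank. Equivalently, what can one see inside a hyperbolic $3$-manifold whose fundamental group has few generators?

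The classical case is that of the images of an algebraically convergent sequence of faithful representations. If the algebraic limit has no parabolics, then it is also the geometric limit, by work of Anderson--Canary \cite{AC} and the Tameness Theorem \cite{Agol,CG}. Biringer and Souto found that this fails badly for unfaithful representations, and proved the following substitute.

\begin{sat}[Biringer--Souto \cite{BS}]\label{BSthm}
Let $(\rho_i)$ be an algebraically convergent sequence of representations of a finitely generated group onto non-elementary Kleinian groups. If the images converge geometrically to a group $G$ without parabolics, then $G$ is finitely generated.
\end{sat}

Their later work \cite{BSthick} describes the manifolds of bounded rank whose injectivity radius is bounded below. Once short geodesics are allowed, limits can be infinitely generated. In the examples of Thurston \cite{Thurston} and Bonahon--Otal \cite{BO}, quasi-Fuchsian manifolds converge to the complement of infinitely many level curves in $S\times\BR$, each curve giving a rank two cusp. We give a name to the topology of these examples.

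\begin{defi*}
A $3$-manifold is \emph{tame up to drilling} if it is homeomorphic to
$$\big(X\cup_{\D X\times\{0\}}(\D X\times[0,\infty))\big)\setminus\bigcup_j\, c_j\times\{j\},$$
where $X$ is a compact $3$-manifold and $c_1,c_2,\dots$ is a finite or infinite sequence of essential simple closed curves in $\D X$.
\end{defi*}

Our main result is that, in the absence of rank one cusps, nothing else can happen.

\begin{sat}\label{main}
Let $N=\BH^3/G$ be a hyperbolic $3$-manifold without rank one cusps. The following are equivalent.
\begin{enumerate}
\item $G$ is the geometric limit of a sequence of Kleinian groups of bounded rank.
\item $N$ is tame up to drilling.
\item There are a finitely generated subgroup $H\subset G$ and discrete faithful representations $\sigma_i:H\to\PSL_2\BC$ that converge algebraically to the inclusion and whose images converge geometrically to $G$.
\end{enumerate}
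\end{sat}

In (1) we assume neither algebraic convergence nor any bound on the topology or the injectivity radius of the approximating manifolds. They may be closed, for instance, and their generators may all be very long. Condition (2) is purely topological, so whether $N$ satisfies (1) does not depend on which hyperbolic metric without rank one cusps it carries. Condition (3) says that the unfaithful sequences of \cite{BS}, however badly they behave, produce no such limit that a faithful sequence does not.

\begin{kor}\label{kor-main}
Let $N$ be a geometric limit of hyperbolic $3$-manifolds of bounded rank, and assume that $N$ has no rank one cusps. Then $N$ embeds in a compact $3$-manifold, and all but finitely many of its ends are cusps.\qed
\end{kor}

Each deleted curve in (2) gives a cusp when $G$ is non-elementary, so Theorem \ref{main} also contains Theorem \ref{BSthm}. The closest earlier classification is due to Ohshika and Soma \cite{OS}, who treat limits of Kleinian surface groups and allow cusps of both ranks. There the approximating manifolds are given as products. Here the main difficulty is to find any product structure at all. We do not settle the case of limits with rank one cusps, such as Brock's \cite{Brock}; section \ref{sec:rankone} explains what is missing.

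The paper is organized as follows. Section \ref{sec:preli} contains preliminaries. In section \ref{sec:cut} we show that any absolutely continuous measure on the convex core of a manifold of bounded rank can be divided into comparable parts by a surface of bounded area. Among other things, we need the consequence that embedded balls in such a core have bounded radius, a question of McMullen treated under additional hypotheses in \cite{Bowditch2,BSthick,Zev}. In section \ref{sec:ends} we deduce that every end of the limit is cut off by surfaces of bounded genus, and that those of least genus stay locally incompressible in the approximating manifolds. Section \ref{sec:products} shows that consecutive surfaces eventually bound products there. As in \cite{BSthick}, this uses Weidmann's acylindrical accessibility. We prove Theorem \ref{main} in section \ref{sec:main}.

\section{Preliminaries}\label{sec:preli}

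All manifolds and surfaces are orientable. We write $CC(M)$ for the convex core of $M$, and count closed manifolds as convex cocompact. See \cite{MT} for background on Kleinian groups.

\subsection{Approximation}\label{sec:approx}
Representations converge \emph{strongly} if they converge algebraically and their images converge geometrically to the image of the limit. We use the following three theorems.

\smallskip
\noindent{\bf Density} \cite{NS,Ohshika}. Every finitely generated non-elementary Kleinian group is a strong limit of faithful, geometrically finite representations without rank one cusps.

\smallskip
\noindent{\bf Dehn filling} \cite{BO,Comar}. Let $\BH^3/\Gamma$ be geometrically finite without rank one cusps. Fill some of its cusps along slopes that tend to infinity on each of them. Then the filled manifolds are eventually hyperbolic and geometrically finite, with no cusps but the unfilled ones. The cores of the filling tori are geodesics whose lengths tend to $0$, and the induced representations of $\Gamma$ converge strongly to the inclusion.

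\smallskip
\noindent{\bf Unlinking} \cite{Otal}. For each closed surface $S$ there is $\ell>0$ such that in a hyperbolic manifold homeomorphic to $S\times\BR$, any finite set of primitive closed geodesics of length less than $\ell$ is isotopic to a set of simple curves on distinct levels.

\smallskip
By the first two theorems and a diagonal argument, a non-elementary geometric limit of groups of rank at most $k$ is also a geometric limit of \emph{convex cocompact} groups of rank at most $k$.

\subsection{Thin parts}\label{sec:thin}
Fix a constant $\epsilon$, smaller than the Margulis constant, such that in the universal cover of any hyperbolic $3$-manifold distinct components of the $\epsilon$-thin part are at distance at least $1$. Thick and thin always refer to $\epsilon$. Fix also $\eta\in(0,1/100)$ such that the injectivity radius is greater than $20\eta$ on the thick part.

The \emph{thick distance} $\delta(x,y)$ is the infimum, over paths from $x$ to $y$, of the length spent in the thick part. A path-connected set of large $\delta$-diameter contains many thick points that are pairwise at distance at least $1$.

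Let $N$ have no rank one cusps, and let $N_0$ be the complement of its open cuspidal thin part. Then $\D N_0$ is a union of tori. A path of bounded thick length meets boundedly many thin components, and each of these has compact intersection with $N_0$. Hence \emph{$\delta$-bounded subsets of $N_0$ are relatively compact}.

Suppose that convex cocompact manifolds $M_i$ converge geometrically to $N$. For large $i$, a compact submanifold $K\subset N_0$ embeds in $M_i$ by maps that converge smoothly to isometries. These can be chosen to send the tori of $\D N_0$ in $K$ to boundaries of Margulis tubes; see \cite[\S2.4]{BCM}. We identify $K$ with its image, and write $K(i)\subset M_i$ for the union of $K$ and these tubes. When using this notation we assume that $K$ contains every torus of $\D N_0$ that it meets. So $K(i)$ is a Dehn filling of $K$, and the lengths of the filling meridians tend to infinity with $i$. On $\delta$-bounded sets, the thick distances of the $M_i$ converge to that of $N$.

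\subsection{Prescribed mean curvature}\label{sec:pmc}
We use the basic theory of sets of finite perimeter \cite{Maggi}. Mean curvature is the sum of the principal curvatures, and is positive on boundaries of balls.

Let $M$ be convex cocompact, let $Z\subset M$ be compact, and let $E\supset Z$ be open, relatively compact and of finite perimeter. Given $\lambda\in\{0,\frac12\}$ and a smooth function $h\ge0$ supported in $E$, set
\begin{equation}\label{functional}
\CF(F)=\Per(F)+\lambda\vol(F)+\int_{M\setminus F}h .
\end{equation}
Intersecting $F$ with a large convex neighborhood of $CC(M)$ does not increase $\CF$. So minimizers among relatively compact sets exist. A local minimizer is a smooth compact submanifold whose boundary has mean curvature $h-\lambda\geq-\lambda$. It has volume at least a universal $v_0>0$ in the $\eta$-ball about any of its thick points at distance at least $\eta$ from the support of $h$.

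If $b$ is an embedded ball of radius $s$, the divergence theorem for the field $\frac{\sinh r}{\sinh s}\D_r$ gives
$$\Per(F\cup b)\le\Per(F)+3\coth(s)\vol(b\setminus F).$$
So a minimizer contains $b$ as soon as $h>3\coth(s)+\lambda$ on $b$. We cover $Z$ by finitely many small balls with closures in $E$, and always take $h$ so large on them that minimizers contain $Z$ in their interior.

\subsection{Negatively curved metrics}
The next lemma is a smooth relative of the curvature bounds of Alexander--Berg--Bishop \cite{ABB} for manifolds with boundary.

\begin{lem}\label{metric}
Let $B$ be a compact connected $3$-submanifold of a hyperbolic manifold $(M,g)$, whose boundary is nonempty and has mean curvature at least $-\frac12$. Let $Z\subset\inte B$ be compact. Then $\inte B$ has a complete metric $\hat g\ge g$ that equals $g$ near $Z$, has bounded sectional curvature at most $-\frac18$, and is convex cocompact.
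\end{lem}

\begin{proof}
Let $d$ be the distance to $\D B$. On a small collar $\{d\le\tau\}$, with $\tau\le1$, we have $\Delta d\le1$. Since $\nabla d$ lies in the kernel of $\Hess d$, there is $c>0$ such that on this collar
$$\tr_P\Hess d\le 1+c\,|\nabla^Pd|^2$$
for every tangent plane $P$. Here $\nabla^Pd$ is the projection of $\nabla d$ to $P$. We may assume that the collar misses $Z$.

Choose a smooth nondecreasing function $u$ with $u(0)=0$, with $u=1$ on $[\tau,\infty)$, and with $u''\le-cu'$. Put $\varphi=u\circ d$ and $\hat g=\varphi^{-2}g$. This metric is complete. We have $\tr_P\Hess\varphi\le u'$, so the $\hat g$-curvature of $P$ is
$$-\varphi^2+\varphi\tr_P\Hess\varphi-|\nabla\varphi|^2\le-u^2+uu'-(u')^2\le-\tfrac12\big(u^2+(u')^2\big).$$
The left side is bounded. By concavity $u'\ge\frac12$ wherever $u\le\frac12$, so the right side is at most $-\frac18$. Finally, a principal curvature $\kappa$ of $\{d=t\}$ becomes $u\kappa+u'$ in the new metric. So the compact sets $\{d\ge t\}$ are convex for small $t$.
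\end{proof}

\section{Cutting the convex core}\label{sec:cut}

In this section we prove:

\begin{prop}\label{cut}
Let $M$ be a convex cocompact hyperbolic $3$-manifold of rank at most $k$, and let $\mu$ be an absolutely continuous probability measure on the interior of $CC(M)$. Then there is a relatively compact set $F\subset M$ with
$$\tfrac14\le\mu(F)\le\tfrac34\quad\text{and}\quad\Per(F)\le32\pi k+14 .$$
\end{prop}

We first estimate the area of the boundary of a convex hull. The argument goes back to Kleiner \cite{Kleiner}, and was applied to convex cores by Agol \cite{Agol}. We include it because the bound must not depend on a lower curvature bound.

\begin{lem}\label{hull}
Let $(\inte B,\hat g)$ be as in Lemma \ref{metric}. Let $V$ be a cover of it with $\pi_1V$ of rank at most $k+1$, and let $\gamma\subset V$ be a closed geodesic. Let $C\subset V$ be the quotient of the closed convex hull of all lifts of $\gamma$ to the universal cover. Then $C$ is compact, and for small $t>0$ its $t$-neighborhood $C_t$ satisfies $\area(\D C_t)\le32\pi k+1$.
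\end{lem}

\begin{proof}
The manifold $B$ is irreducible, has nonempty boundary and has word hyperbolic fundamental group. By Thurston's hyperbolization theorem, $\pi_1B$ is isomorphic to a convex cocompact Kleinian group of infinite covolume. Its finitely generated subgroups are therefore quasiconvex \cite[Proposition 7.1]{Morgan}. In pinched negative curvature, the convex hull of a quasiconvex set lies within bounded distance of it \cite{Bowditch1}. So $C$ is compact.

The surfaces $\D C_t$ are $C^{1,1}$, and $\chi(\D C_t)=2\chi(C_t)\ge-2k$. For $0<t\le1$, moving along normal geodesics gives a bilipschitz map $\D C_1\to\D C_t$. At almost every $x\in\D C_1$ its differential is a Jacobi tensor $J_t$, which extends smoothly to $t=0$, and the shape operator of $\D C_t$ is $A_t=J_t'J_t^{-1}\ge0$. The Gauss equation and the Gauss--Bonnet theorem give
$$\tfrac18\area(\D C_t)\le4\pi k+\int_{\D C_1}\det J_t' .$$
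The integrands are uniformly bounded, so it suffices to show that $\det J_0'=0$ at every such $x$.

Suppose not. Then $A_t^{-1}$ stays bounded as $t\to0$, so $A_t\ge2\alpha$ for some $\alpha>0$ and all small $t$. Let $p\in C$ be the foot of the normal geodesic through $x$. Let $\Sigma$ be a small smooth surface through $p$, orthogonal to this geodesic, with shape operator $\alpha\operatorname{Id}$ at $p$. By Riccati comparison, the parallel surface $\Sigma_1$ at distance $1$ has shape operator strictly less than $A_1$ at $x$. So near $x$ the surface $\Sigma_1$ meets $C_1$ only at $x$.

Let $s$ be the signed distance from $\Sigma$. If $q\in C$ is close to $p$ and $s(q)\ge0$, then flowing $q$ along $\nabla s$ for time $1-s(q)$ gives a point of $C_1\cap\Sigma_1$ near $x$. This point is $x$, and hence $q=p$. So near $p$, the strictly convex function $\psi=e^s-1$ is negative on $C\setminus\{p\}$, and $\psi(p)=0$.

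Take a small ball $b$ about $p$, and $\beta>0$ so small that the set $O=C\cap b\cap\{\psi>-\beta\}$ has closure in the interior of $b$. The function $\psi$ has no local maximum along a geodesic. So $O$ is disjoint from $\gamma$, and from every geodesic segment in $C$ whose endpoints are not in $O$. Then $C\setminus O$ lifts to a closed convex set containing the lifts of $\gamma$. This contradicts the definition of $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
Suppose there is no such set. Call a relatively compact set \emph{small} if it has perimeter at most $A=32\pi k+14$ and measure less than $\frac14$. By assumption, a set of perimeter at most $A$ and measure at most $\frac34$ is small. We will exhaust the interior of the convex core by geodesic complexes, and show that each lies in a small set.

Write $M=\BH^3/\Gamma$, with generators $\gamma_1,\dots,\gamma_k$. Pick a nontrivial $\gamma_0\in\Gamma$ and a point $o$ on its axis. Consider the complex with one $n$-simplex for each $\Gamma$-orbit in $\Gamma^{n+1}$, for $n\le3$. Map it to $M$ by sending $(g_0,\dots,g_n)$ to the geodesic simplex with vertices $g_0o,\dots,g_no$. Let $Z_0$ consist of the vertex and the edges $(1,\gamma_0),\dots,(1,\gamma_k)$.

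Since the $\gamma_j$ generate $\Gamma$, the complex is exhausted by finite subcomplexes $Z_0\subset Z_1\subset\cdots$ in which each step adds either a triangle with two sides already present, together with its third side, or a tetrahedron whose faces are already present. In particular $\pi_1Z_0\to\pi_1Z_n$ is onto for all $n$. The convex hull of $\Gamma o$ is the union of the simplices with vertices in $\Gamma o$, and its closure contains the convex hull of the limit set. So the images $|Z_n|\subset M$ satisfy $\mu(|Z_n|)\to1$. The following claim is therefore a contradiction.

\begin{claim}
Each $|Z_n|$ lies in a small open set $E_n$.
\end{claim}

For $n=0$, take a thin neighborhood of the graph $|Z_0|$. Given $E_n$, minimize \eqref{functional}, with $\lambda=0$, $Z=|Z_n|$ and $E=E_n$, among sets of measure at most $\frac12$. A minimizer has perimeter at most $\CF(E_n)\le A$, so it is small. The constraint is thus inactive, and \S\ref{sec:pmc} applies. Let $B$ be the component of the minimizer that contains $|Z_n|$, and let $\hat g$ be given by Lemma \ref{metric}.

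Let $V$ be the cover of $\inte B$ corresponding to the image of $\pi_1Z_n$. Then $Z_n$ lifts to $V$, and the edge $(1,\gamma_0)$ lifts to a closed geodesic $\gamma$ through the vertex. Let $C\subset V$ be as in Lemma \ref{hull}. Every simplex of $Z_n$ is built from its vertices by repeated geodesic coning, and these geodesics are also $\hat g$-geodesics. So the lift of $Z_n$ lies in $C$. Let $U\subset B$ be the projection of $\inte C_t$, for small $t$. It is an open set containing $|Z_n|$, and $\mu(U)\le\mu(B)<\frac14$. Its boundary lies in the projection of $\D C_t$. As $g\le\hat g$, we get $\Per(U)\le32\pi k+1$.

The simplex added at the next step has an open convex neighborhood $T\subset\BH^3$ whose boundary has area at most $13$. Cutting $T$ by a moving half-space and projecting to $M$, we join the image $T'$ of $T$ to the empty set through sets of perimeter at most $13$, whose measures vary continuously. So $\mu(T')<\frac14$. Thus $E_{n+1}=U\cup T'$ has perimeter at most $A$ and measure less than $\frac12$, and is small.
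\end{proof}

A \emph{grid of size $n$} in $M$ is a finite $\frac\eta2$-separated set of points of injectivity radius at least $10\eta$, with pairwise disjoint subsets $R_1,\dots,R_n$, the rows, and pairwise disjoint subsets $C_1,\dots,C_n$, the columns. We require that each row meets each column, and that each row and column is connected when points at distance less than $4\eta$ are declared adjacent.

\begin{kor}\label{grid}
Let $M$ be convex cocompact of rank at most $k$. The size of a grid whose $\eta$-neighborhood lies in $CC(M)$ is bounded in terms of $k$. So is the radius of an embedded ball in $CC(M)$.
\end{kor}

\begin{proof}
Choose $v_j\in R_j\cap C_j$. Let $\mu$ be normalized volume on the union of the $\frac\eta4$-balls about the $v_j$, and let $F$ be given by Proposition \ref{cut}. For a point $v$ of the grid, let $u(v)$ be the proportion of the $\frac\eta4$-ball about $v$ that lies in $F$. The $5\eta$-balls about points of the grid are embedded and have bounded overlap. The Poincar\'e inequality on these balls gives a constant $c=c(k)$ with
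$$\sum_vu(v)(1-u(v))\le c,\qquad\sum_{v,w\text{ adjacent}}|u(v)-u(w)|\le c .$$
Put $u_j=u(v_j)$. Joining $v_j$ to $v_l$ inside $R_j\cup C_l$ shows that $\sum_{j,l}|u_j-u_l|\le2nc$. Therefore
$$\frac38\le2\mu(F)(1-\mu(F))=\frac1{n^2}\sum_{j,l}(u_j-u_l)^2+\frac2n\sum_ju_j(1-u_j)\le\frac{4c}n .$$
This bounds $n$. A large embedded ball contains a large grid, for example on a horosphere through its center.
\end{proof}

\section{Cross-sections of ends}\label{sec:ends}

In this section and the next, $N=\BH^3/G$ has no rank one cusps, $G$ is non-elementary, and $N$ is the geometric limit of convex cocompact manifolds $M_i=\BH^3/\Gamma_i$ of rank at most $k$. We pass to subsequences freely.

\begin{lem}\label{boundary}
The conformal boundary $\Omega(G)/G$ is compact.
\end{lem}

\begin{proof}
We may assume that the limit sets $\Lambda(\Gamma_i)$ converge to a closed $G$-invariant set $\Lambda_\infty\supset\Lambda(G)$. Their convex hulls then converge as well.

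The set $\Lambda_\infty\cap\Omega(G)$ has measure zero. Otherwise, move along a ray in $\BH^3$ towards one of its Lebesgue density points. The injectivity radius of $N$ tends to infinity along the ray. The visual measure of $\Lambda_\infty$ tends to $1$, so the convex hull of $\Lambda_\infty$ contains larger and larger balls centered on the ray. The cores $CC(M_i)$ would then contain arbitrarily large embedded balls, against Corollary \ref{grid}.

On $\Omega_\infty=\BS^2\setminus\Lambda_\infty$, the Poincar\'e metrics of $\Omega(\Gamma_i)$ converge to that of $\Omega_\infty$. A divergent sequence $g_i\in\Gamma_i$ has its attracting and repelling limit points in $\Lambda_\infty$. So a compact subset of $\Omega_\infty$ that is disjoint from its nontrivial $G$-translates is also disjoint from its nontrivial $\Gamma_i$-translates for large $i$. Bers' area inequality \cite{Bers} for the $\Gamma_i$ now gives $\area(\Omega_\infty/G)\le4\pi(k-1)$.

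The set $\Omega(G)$ differs from $\Omega_\infty$ by a null set, and its Poincar\'e metric is no larger. So $\Omega(G)/G$ has finite area. By Ahlfors' lemma, a puncture would give a rank one cusp of $N$. Hence $\Omega(G)/G$ is compact.
\end{proof}

It follows that $\D CC(N)$ is compact. Apart from finitely many convex cocompact ends, which have product neighborhoods, every end of $N_0$ has a neighborhood inside $CC(N)$. Fix such an end $\CE$; we do not yet know that it is isolated. Fix also a proper ray $r$ in the interior of the thick part, from a base point $*$ to $\CE$.

\begin{lem}\label{balls}
There is $m$ with the following property. For every compact $K\subset N_0$ there are at most $m$ closed $\eta$-balls, centered at thick points as far from $K$ as we like, that separate $K$ from $\CE$ in the thick part of $N$.
\end{lem}

\begin{proof}
Take a maximal $\eta$-separated subset of the thick part, and join points at distance less than $3\eta$. This gives a locally finite graph in which every thick path is shadowed by an edge path, so $r$ determines an end of the graph.

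Halin's theorems \cite{Halin} state that an end which contains arbitrarily many disjoint rays contains a subdivision of the hexagonal half-plane grid; see also \cite[Chapter 8]{Diestel}. In that case there would be grids of every size deep inside $CC(N)$. Compact subsets of the interior of $CC(N)$ lie in $CC(M_i)$ for large $i$, so this contradicts Corollary \ref{grid}.

Thus the end contains at most $m$ disjoint rays, for some $m$. By Menger's theorem, every ball in the graph is separated from the end by at most $m$ vertices, which lie outside the ball or on its boundary. The $\eta$-balls about these vertices are as required.
\end{proof}

Next we enclose long stretches of $\CE$ in submanifolds to which Lemma \ref{metric} applies.

\begin{lem}\label{enclose}
For every compact $K\subset N_0$ there is a neighborhood $U$ of $\CE$ with the following property. For every compact connected $Z\subset U$ there is a compact $K'\subset N_0\setminus K$ such that, for large $i$, there is a compact connected submanifold $B_i\subset K'(i)$ that contains $Z(i)$ in its interior and whose boundary has mean curvature at least $-\frac12$.
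\end{lem}

\begin{proof}
Take balls as in Lemma \ref{balls}, at a large thick distance from $K$ to be specified below. Remove their $\delta$-neighborhood of radius $3$ from $N_0$, and let $U$ be the component that contains $\CE$.

Given $Z\subset U$, minimize \eqref{functional} in $M_i$ with $\lambda=\frac12$, for the compact set $Z(i)$ and a slightly larger open set $E$. We may take the volume and perimeter of $E$ to be bounded independently of $i$. Let $B_i$ be the component of a minimizer that contains $Z(i)$. Its volume is at most $2\CF(E)$. By the volume estimate in \S\ref{sec:pmc}, it lies in a $\delta$-neighborhood of $Z(i)$ whose radius does not depend on $i$. So for large $i$ everything below takes place in the filling of a fixed compact subset of $N_0$. It remains to keep $B_i$ away from $K$.

By the coarea formula, we can change the radii of the balls within $[\eta,2\eta]$ so that their boundaries meet the boundary of the thin part of $M_i$ in curves of bounded length. Let $O$ be the part of the thick part that lies in the balls or is separated by them from $\CE$. Extend $O$ into each tube by coning orthogonally to the core. The cone over a curve of length $\ell$ on the boundary of a tube has area at most $\ell$. So $O$ is bounded by a surface of area at most some $a=a(m)$, which lies in the balls and the tubes that they meet.

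The set $O$ misses the support of $h$. Comparing the minimizer with the set obtained by deleting $B_i\cap O$ from it, we get $\frac12\vol(B_i\cap O)\le a$. As $B_i$ is connected, the volume estimate shows that $B_i\cap O$ lies within a thick distance of the balls that depends only on $m$. So if the balls were chosen far enough from $K$, then $B_i$ stays at thick distance at least $1$ from $K$.
\end{proof}

Choose a compact connected $K_0\subset N_0$ that contains $*$, carries a non-elementary subgroup of $G$, and is such that every closed connected surface embedded in $N_0\setminus K_0$ separates $N_0$. To see that this is possible, suppose that every compact set misses some nonseparating surface. We could then choose $k+1$ surfaces with dual loops, each surface disjoint from the earlier loops. Their images in $M_i$ would give $b_1(M_i)>k$.

A closed oriented singular surface in $N_0\setminus K_0$ \emph{crosses} if its algebraic intersection number with $r$ is nonzero. Let $\chi_-$ denote the sum of $|\chi|$ over the components of a surface other than spheres. For compact $K\supset K_0$, let $n(K)$ be the least value of $\chi_-$ on crossing surfaces in $N_0\setminus K$.

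By Gabai's theorem that the singular and embedded Thurston norms agree \cite[Corollary 6.18]{Gabai}, the value $n(K)$ is attained by an embedded surface. Passing to a component, we may take it connected, and it then separates $K_0$ from $\CE$. It is not a sphere or a torus, since a sphere or torus in $N$ bounds a region that carries an abelian group and has compact intersection with $N_0$.

The numbers $n(K)$ increase with $K$, and they are bounded. Indeed, let $Y$ be the union of the balls from Lemma \ref{balls} and the thin components that they meet, of which there are at most $m$. All intersections of two or more of these sets are convex, so $b_1(Y)$ is bounded in terms of $m$. The boundary of a regular neighborhood of $Y$ has total genus at most $b_1(Y)$, and one of its components crosses.

Enlarge $K_0$ so that $n(K)$ has the same value $n$ for all $K\supset K_0$. A \emph{cross-section} is a connected embedded crossing surface in the interior of $N_0\setminus K_0$ with $\chi_-=n$. There are cross-sections outside every compact set. From now on, $U$ is the neighborhood given by Lemma \ref{enclose} for $K=K_0$.

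\begin{lem}\label{incompressible}
Let $Z\subset U$ and $B_i$ be as in Lemma \ref{enclose}, and let $S\subset Z$ be a cross-section. Then $S$ is incompressible in $B_i$ for large $i$.
\end{lem}

\begin{proof}
Otherwise, a compression gives a surface $S'$ without sphere components, homologous to $S$ in $B_i$, with $\chi_-(S')<n$. Triangulate $S'$ with boundedly many triangles, and straighten them in the metric of Lemma \ref{metric}. A geodesically ruled triangle has area at most $8\pi$. So the inclusion of $S'$ is homotopic in $B_i$ to a smooth map $f$ whose hyperbolic area is bounded in terms of $n$.

Let $T$ be one of the filling tubes of $K'(i)$. By the coarea formula, there is a concentric tube $T'\subset T$, with boundary within distance $1$ of $\D T$, such that $f^{-1}(\D T')$ is a $1$-manifold whose image has bounded length. Let $P$ be a component of $f^{-1}(T')$. The class of $f(\D P)$ in $H_1(\D T')$ is a multiple of the meridian. The length of the meridian tends to infinity, so this class vanishes for large $i$. As $\D T'$ is a torus and $P$ is connected, $f|_{\D P}$ extends to a map $P\to\D T'$.

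Make this replacement for every $P$ and every $T$, and push the result radially out of the tubes. We obtain a map $S'\to K'\subset N_0\setminus K_0$. The tubes miss $r$, so its intersection number with $r$ is that of $S$. This contradicts the definition of $n$.
\end{proof}

\section{Finding products}\label{sec:products}

Choose disjoint cross-sections $S_1,S_2,\dots$ that leave every compact set, with $S_{j+1}$ on the side of $S_j$ that faces $\CE$. We take $S_1$ so far out that this side of it lies in $U$. Let $Q_{j,l}\subset N_0$ be the region between $S_j$ and $S_l$. In this section we prove:

\begin{prop}\label{products}
After passing to a subsequence of $(M_i)$, the following holds for all large $j$. The region $Q_{j,j+1}$ is compact, and its filling $Q_{j,j+1}(i)$ is homeomorphic to $S_j\times[0,1]$ for all large $i$.
\end{prop}

We will show that otherwise the $M_i$ contain too many incompressible surfaces.

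\begin{lem}\label{count}
Given $k$ and $n$, there is $q$ with the following property. A convex cocompact hyperbolic $3$-manifold $M$ of rank at most $k$ does not contain $q$ disjoint, closed, connected, incompressible surfaces of Euler characteristic $-n$ such that essential simple closed curves on different surfaces are never freely homotopic.
\end{lem}

Recall that an action on a tree is \emph{$\kappa$-acylindrical} if no nontrivial element fixes a segment of length greater than $\kappa$. We use two results about such actions. By Weidmann \cite{Weidmann}, if a non-cyclic, freely indecomposable group of rank at most $k$ acts minimally and $\kappa$-acylindrically on a tree, then the quotient graph has at most $1+2\kappa(k-1)$ vertices. By DeBlois \cite{DeBlois}, if $S$ is a connected, two-sided, incompressible surface in a closed hyperbolic $3$-manifold and is neither a fiber nor a semi-fiber, then the action on the dual tree is $\kappa$-acylindrical for some $\kappa$ depending only on the genus of $S$.

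\begin{proof}
Compactify $M$, and cut it along compressing disks that miss the surfaces until the boundary is incompressible. By Grushko's theorem, at most $k$ of the pieces are not balls, and each has rank at most $k$. So we may assume that $\D M$ is incompressible. It has at most $k$ components, so at most $k$ of the surfaces are boundary parallel. Discard these. The action of $\pi_1M$ on the tree dual to the remaining surfaces is then minimal. We may assume that at least two surfaces remain.

Suppose that a nontrivial element fixes a segment of the tree. If two consecutive edges lay over different surfaces, the annulus theorem would give an embedded essential annulus between these surfaces, against the hypothesis. So all its edges lie over one surface $S$, and the element fixes a segment of the same length in the tree dual to $S$.

Glue an acylindrical hyperbolic manifold to each component of $\D M$. The result is a closed hyperbolic manifold in which $M$ is $\pi_1$-injective. There $S$ is neither a fiber nor a semi-fiber: its complement contains an acylindrical piece or, if nothing was glued, a closed incompressible surface not parallel to $S$. So DeBlois' theorem bounds the length of the segment in terms of $n$. Weidmann's theorem now bounds the number of vertices of the quotient graph. Its first Betti number is at most $k$, so the number of edges is bounded too.
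\end{proof}

\begin{proof}[Proof of Proposition \ref{products}]
Call a pair $j<l$ \emph{trivial} if $Q_{j,l}$ is compact and $Q_{j,l}(i)$ is a product for all large $i$. After a diagonal argument, we may assume that for every other pair, either $Q_{j,l}$ is noncompact or $Q_{j,l}(i)$ is a product for only finitely many $i$.

If $(j,l)$ is trivial, then so is every pair between $j$ and $l$. Indeed, by Lemma \ref{incompressible} with $Z=Q_{j,l}$, the intermediate cross-sections are incompressible in the product $Q_{j,l}(i)$, and so are isotopic to levels. Hence, if the proposition fails, we can pass to a subsequence of $(S_j)$ in which no pair is trivial. Assume this, and set
$$R_j=S_{j-1}\cup S_j\cup S_{j+1}\cup(r\cap Q_{j-1,j+1}).$$
These sets are compact and leave every compact set.

Let $D$ be a large constant depending only on $n$, and let $q$ be given by Lemma \ref{count}. Choose a set $J$ of $q$ indices such that the $\delta$-neighborhoods of radius $D+2$ of the $R_j$, for $j\in J$, are pairwise disjoint and lie in $U$. Let $Z\subset U$ be a compact connected set containing these neighborhoods. Take $i$ large, let $B_i$ be given by Lemma \ref{enclose}, and let $\hat g$ be given by Lemma \ref{metric}, with $\hat g=g$ on $Z(i)$.

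\begin{claim}
For $j\in J$, every essential simple closed curve $c\subset S_j$ is freely homotopic in $M_i$ to a closed geodesic within thick distance $D$ of $R_j$.
\end{claim}

By Lemma \ref{incompressible}, the surfaces $S_{j-1}$, $S_j$ and $S_{j+1}$ are $\pi_1$-injective in $B_i$. Extend $c$ to a one-vertex triangulation of $S_j$. Homotope $S_j$ in $(\inte B_i,\hat g)$ to a simplicial ruled surface $f$ that sends $c$ to a closed geodesic; see \cite{Canary,BSthick}. The induced metric has curvature at most $-\frac18$ and cone angle at least $2\pi$ at the vertex. So its area is at most $16\pi n$.

We first show that the image of $f$ meets $R_j$. Suppose not. It cannot lie between $S_{j-1}$ and $S_{j+1}$, for it would then miss $r$, while its intersection number with $r$ is that of $S_j$. So one of these two surfaces, say $S'$, separates it from $S_j$ in $B_i$. Then $\pi_1S_j$ fixes vertices of both types in the tree dual to $S'$, and so is conjugate into $\pi_1S'$. The two surfaces have the same genus, so they are homotopic. By Waldhausen \cite[\S5]{Waldhausen}, they bound a product in $B_i$. Thus the region of $N_0$ between them is compact and its filling is a product. For large $i$ this contradicts our assumption.

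Now let $y$ be a point of the surface such that $f(y)$ is thick and lies within thick distance $D$ of $R_j$. The $2\eta$-ball about $f(y)$ is an embedded hyperbolic ball in $B_i$. Since $f$ is $\pi_1$-injective, the $\eta$-disk about $y$ is embedded, and has area at least $\pi\eta^2$. The area bound therefore limits the number of such points that are pairwise at distance at least $1$. The image of $f$ is connected and meets $R_j$, so if $D$ is large in terms of $n$, it stays within thick distance $D$ of $R_j$. There $\hat g=g$, so $f(c)$ is a closed geodesic of $M_i$. This proves the claim.

By the claim and the loop theorem, the surfaces $S_j$ with $j\in J$ are incompressible in $M_i$. Essential simple curves on different ones have disjoint geodesic representatives, and so are not freely homotopic. This contradicts Lemma \ref{count}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

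If $G$ is finitely generated, then (1) and (3) hold trivially and (2) is the Tameness Theorem. So assume that $G$ is infinitely generated, and in particular non-elementary. Clearly (3) implies (1).

\subsection*{(1) implies (2)}
By \S\ref{sec:approx} we are in the setting of sections \ref{sec:ends} and \ref{sec:products}. Let $\CE$ be an end of $N_0$ that is not convex cocompact. Let $Q=Q_{j,j+1}$, with $j$ large enough for Proposition \ref{products}.

\begin{claim}
$Q$ is obtained from $S_j\times[0,1]$ by removing open regular neighborhoods of finitely many essential simple closed curves on distinct levels.
\end{claim}

We first check that $Q$ is hyperbolizable. Apply Lemmas \ref{enclose} and \ref{metric} with $Z=Q$. For large $i$, the metrics of $N$ and $M_i$ are $C^2$-close near the boundary tori of $Q$. So we can remove the filling tubes of $Q(i)$ from $(\inte B_i,\hat g)$ and put back the cusps of $N$, keeping the curvature pinched negative. The resulting complete manifold is irreducible, and every $\BZ^2$ in its fundamental group is conjugate into one of these cusps. By Lemma \ref{incompressible}, the surfaces $S_j$ and $S_{j+1}$ are incompressible in it. Hence $Q$ is irreducible and atoroidal. By Thurston's hyperbolization theorem, its interior has a geometrically finite hyperbolic metric without rank one cusps.

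The slopes defining the fillings $Q(i)$ tend to infinity. By the Dehn filling theorem, for large $i$ the interior of $Q(i)$ has a hyperbolic metric in which the cores of the filling tori are arbitrarily short geodesics. As $Q(i)$ is a product, the claim follows from Otal's unlinking theorem.

Stacking the regions $Q_{j,j+1}$, we see that $\CE$ has a neighborhood obtained from a product $S\times[0,\infty)$ by removing neighborhoods of a discrete sequence of essential level curves. In particular every end of $N_0$ is isolated. The space of ends is compact, so it is finite. Choose disjoint neighborhoods of the ends of $N_0$ of the above form, using products for the convex cocompact ends. The closure $X$ of their complement in $N_0$ is compact. Putting the cusps back and adjusting the levels, we see that $N$ is tame up to drilling.

\subsection*{(2) implies (3)}
Write $N$ as in the definition. Since $G$ is infinitely generated, there are infinitely many curves $c_j$. Let $X_l\subset N$ be the part below level $l+\frac12$. Filling in the curves above this level and collapsing the collar gives a retraction $N\to X_l$. So the groups $G_l=\pi_1X_l$ form an increasing sequence of finitely generated subgroups with union $G$, and they converge geometrically to $G$. Put $H=G_0$.

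The torus around each deleted curve is incompressible, because $N$ is irreducible and is not a solid torus. So the first $l$ curves give rank two cusps of $\BH^3/G_l$. Let $\mu_j$ be the meridian of the $j$-th curve, and $\lambda_j$ the longitude given by its level surface. Filling along $\mu_j+p\lambda_j$ amounts to cutting the collar along that level and regluing by a power of the Dehn twist about $c_j$. So if we fill all $l$ cusps in this way, the collar is again a product. If $G_{l,p}$ is the fundamental group of the filled manifold, the composition
$$H\longrightarrow G_l\longrightarrow G_{l,p}$$
is therefore an isomorphism.

By the density and Dehn filling theorems, the inclusion of $G_l$ is a strong limit of representations that factor through discrete faithful representations of groups $G_{l,p}$. Their restrictions to $H$ are faithful and have the same images. So these restrictions converge algebraically to the inclusion of $H$, and their images converge geometrically to $G_l$. Letting $l\to\infty$ and taking a diagonal sequence gives (3).\qed

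\section{Rank one cusps}\label{sec:rankone}

Section \ref{sec:cut} and Lemma \ref{count} concern only the approximating manifolds, and apply whatever cusps the limit has. The essential use of our hypothesis is the properness of the thick distance on $N_0$. It ensures that the region between two cross-sections in $M_i$ is a Dehn filling of a piece of $N$. When $N$ has rank one cusps, that region may also contain parts which escape to infinity along long Margulis tubes, and the limit may have infinitely many degenerate ends \cite{OS}. Condition (2) must then be replaced by one that allows level subsurfaces to be deleted as well as level curves. We expect that (1) and (3) remain equivalent in this generality, but we have not proved it.

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem{ABB} S. Alexander, I. D. Berg and R. Bishop, \emph{Geometric curvature bounds in Riemannian manifolds with boundary}, Trans. Amer. Math. Soc. 339 (1993).

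\bibitem{AC} J. Anderson and R. Canary, \emph{Cores of hyperbolic 3-manifolds and limits of Kleinian groups}, Amer. J. Math. 118 (1996).

\bibitem{Bers} L. Bers, \emph{Inequalities for finitely generated Kleinian groups}, J. Analyse Math. 18 (1967).

\bibitem{BS} I. Biringer and J. Souto, \emph{Algebraic and geometric convergence of discrete representations into $\PSL_2\BC$}, Geom. Topol. 14 (2010).

\bibitem{BSthick} I. Biringer and J. Souto, \emph{Thick hyperbolic 3-manifolds with bounded rank}, arXiv:1708.01774.

\bibitem{BO} F. Bonahon and J.-P. Otal, \emph{Vari\'et\'es hyperboliques \`a g\'eod\'esiques arbitrairement courtes}, Bull. London Math. Soc. 20 (1988).

\bibitem{Bowditch1} B. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995).

\bibitem{Bowditch2} B. Bowditch, \emph{An upper bound for injectivity radii in convex cores}, Groups Geom. Dyn. 7 (2013).

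\bibitem{Brock} J. Brock, \emph{Iteration of mapping classes and limits of hyperbolic 3-manifolds}, Invent. Math. 143 (2001).

\bibitem{BCM} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups, II}, Ann. of Math. 176 (2012).

\bibitem{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem{Canary} R. Canary, \emph{Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993).

\bibitem{Comar} T. Comar, \emph{Hyperbolic Dehn surgery and convergence of Kleinian groups}, Ph.D. thesis, University of Michigan, 1996.

\bibitem{DeBlois} J. DeBlois, \emph{Explicit rank bounds for cyclic covers}, Algebr. Geom. Topol. 16 (2016).

\bibitem{Diestel} R. Diestel, \emph{Graph Theory}, Graduate Texts in Mathematics 173, Springer.

\bibitem{Gabai} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

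\bibitem{Halin} R. Halin, \emph{\"Uber die Maximalzahl fremder unendlicher Wege in Graphen}, Math. Nachr. 30 (1965).

\bibitem{Kleiner} B. Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. 108 (1992).

\bibitem{Maggi} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{MT} K. Matsuzaki and M. Taniguchi, \emph{Hyperbolic Manifolds and Kleinian Groups}, Oxford University Press, 1998.

\bibitem{Morgan} J. Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in The Smith Conjecture, Academic Press, 1984.

\bibitem{NS} H. Namazi and J. Souto, \emph{Non-realizability and ending laminations: proof of the density conjecture}, Acta Math. 209 (2012).

\bibitem{Ohshika} K. Ohshika, \emph{Realising end invariants by limits of minimally parabolic, geometrically finite groups}, Geom. Topol. 15 (2011).

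\bibitem{OS} K. Ohshika and T. Soma, \emph{Geometry and topology of geometric limits I}, arXiv:1002.4266.

\bibitem{Otal} J.-P. Otal, \emph{Les g\'eod\'esiques ferm\'ees d'une vari\'et\'e hyperbolique en tant que n\oe uds}, in Kleinian Groups and Hyperbolic 3-Manifolds, London Math. Soc. Lecture Note Ser. 299, 2003.

\bibitem{Thurston} W. Thurston, \emph{Hyperbolic structures on 3-manifolds, II}, arXiv:math/9801045.

\bibitem{Waldhausen} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\bibitem{Weidmann} R. Weidmann, \emph{The Nielsen method for groups acting on trees}, Proc. London Math. Soc. 85 (2002).

\bibitem{Zev} M. Zevenbergen, \emph{Arithmetic hyperbolic manifolds with bounded rank}, arXiv:2610.18841.

\end{thebibliography}

\end{document}
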